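\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ad}{\mathbf{A}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\Zt}{\mathsf{Z}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Lip}{\operatorname{Lip}}
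\newcommand{\Ad}{\operatorname{Ad}}

\title{Secondary terms for nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 14G05; Secondary 11G50, 11M41, 14M27, 37A17}
\keywords{Manin conjectures, height zeta functions, nilmanifolds, secondary terms}

\begin{document}

\begin{abstract}
By following polynomial arcs into the boundary, we prove Manin's conjecture, with a full polynomial main term and a power-saving error, for all smooth projective varieties over number fields on which a connected nilpotent linear group has a dense orbit with a rational point. For unipotent groups we treat every big line bundle.
\end{abstract}

\maketitle

\section{Introduction}

In the examples that first suggested it, Manin's conjecture holds in a strong form. The height zeta function continues past its rightmost pole, and the number of points of height at most $B$ is $B$ times a polynomial in $\log B$, up to a power saving. Such continuations are known for flag varieties \cite{FMT}, toric varieties \cite{BT,CLT1}, toric bundles over flag varieties \cite{StT}, compactifications of vector groups \cite{CLT2}, and two-sided compactifications of unipotent groups \cite{ShT}. Each comes from a spectral expansion adapted to the case at hand.

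Much less is known for general one-sided actions of non-abelian groups. Tanimoto and Tschinkel \cite{TT} treated the $ax+b$ group under restrictions on the boundary. Wang \cite{Wang} removed the main restriction over $\QQ$, obtained the leading term, and raised the problem of secondary terms. Very recently, Takloo-Bighash, Tanimoto and Tschinkel \cite{TBTT} proved Manin's asymptotic for, among other varieties, one-sided compactifications of connected solvable groups, assuming normal crossings when both the torus and the unipotent radical are nontrivial. Their main theorem also concerns only the leading term. We know of no earlier power saving even for general one-sided compactifications of the Heisenberg group.

We prove the strong form for all nilpotent groups. Let $X$ be a smooth projective variety of positive dimension over a number field $k$. Let $G$ be a connected nilpotent linear algebraic group over $k$, acting on $X$ from the right with a dense orbit $U$. Assume $U(k)\ne\emptyset$, and let $\rho$ be the rank of $\Pic(X)$.

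\begin{theorem}\label{main}
Let $\mathsf H$ be the height given by a smooth adelic metric on $K_X^{-1}$. There exists $\delta>0$ such that $\sum_{x\in U(k)}\mathsf H(x)^{-s}$, which converges for $\Re(s)>1$, continues meromorphically to $\Re(s)>1-\delta$. It has polynomial growth in vertical strips, and its only pole is at $s=1$, of order $\rho$. Moreover,
\begin{equation}\label{count}
\#\{x\in U(k):\mathsf H(x)\le B\}=B\,P(\log B)+O(B^{1-\delta}),
\end{equation}
where $P$ is a polynomial of degree $\rho-1$ whose leading coefficient is Peyre's constant \eqref{peyre}.
\end{theorem}

For a big line bundle $L$, recall the invariants of \cite{BM}: $a(L)$ is the least $a$ such that $aL+K_X$ is pseudo-effective, and $b(L)$ is the codimension of the smallest face of the pseudo-effective cone containing $a(L)L+K_X$.

\begin{theorem}\label{big}
Suppose $G$ is unipotent. Let $\mathsf H_L$ be the height given by a smooth adelic metric on a big line bundle $L$. There exist $\delta>0$ and a polynomial $P_L$ of degree exactly $b(L)-1$ such that
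\[
\#\{x\in U(k):\mathsf H_L(x)\le B\}=B^{a(L)}P_L(\log B)+O(B^{a(L)-\delta}).
\]
\end{theorem}

\begin{remark}
The stabilizer is arbitrary, the torus in $G$ need not be split, and the boundary may be non-split and arbitrarily singular. All five classes of varieties in the first paragraph satisfy the hypotheses of Theorem~\ref{main}. So do two-sided compactifications of connected solvable groups, and Theorem~\ref{big} covers Schubert cells; see \S\ref{examples}.
\end{remark}

Let us sketch the proof when $k=\QQ$ and $G=N$ is unipotent. The height zeta function is a weighted sum of values of one function $\Phi$ on a nilmanifold $N(\RR)/\Gamma$. Up to a convergent error, a rational point meets the boundary components $D_j$ transversally and at general points. We record these contacts by ideals $\mm_j$, one for each $j$.

The first observation is that the polar part of an arc transverse to $D_j$ is a \emph{polynomial} curve in $N$. (Polar parts also underlie the study of rational curves in \cite{BHM}.) By the Chinese remainder theorem, the points of $N(\RR)/\Gamma$ with prescribed $(\mm_j)$ then lie on polynomial sequences. The quantitative Leibman theorem of Green and Tao \cite{GT} applies to these sequences, and the properness of $X$ rules out its obstruction. This saves a power for each \emph{individual} tuple $(\mm_j)$, even if the $\mm_j$ are prime (Corollary~\ref{primes}). Here we depart from \cite{TBTT}, where averaging over contacts is used to contract an $L^2$ norm.

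The second observation concerns tuples in which only the $\mm_j$ with $j$ in a subset $I$ are large. The points then equidistribute on orbits of a subgroup $N_I$, which need not be normal. Inclusion--exclusion over $I$, in the spirit of the hyperbola method of \cite{BB}, writes the multivariable height zeta function as
\[
\sum_I h_I(z)\prod_{j\in I}\zeta_{k_j}(1+z_j),
\]
where $k_j$ is the field of constants of $D_j$ and each $h_I$ is holomorphic past $z=0$ (Theorem~\ref{continuation}). This formula accounts for all the secondary terms. A central torus only twists the zeta factors by Hecke characters, and we handle it as in \cite{BT,CLT1}.

We do not treat general one-sided compactifications of solvable groups that are not nilpotent, such as the $ax+b$ group. There, fixing the torus coordinate conjugates the arcs by units and turns them into Laurent polynomials, whose constant terms do not oscillate. This is the phenomenon behind the special divisors of \cite{Wang}. We also do not compute $\delta$.

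\subsection{Conventions}
Varieties are geometrically integral. At a finite place, \emph{smooth} means locally constant. We write $\ad$ and $\ad_f$ for the adeles and finite adeles of $\QQ$. Implied constants may depend on $X$, $G$, the metrics and our fixed auxiliary choices. They may also depend on a compact set containing $\Re(z)$, when a complex vector $z$ is present. The letter $C$ denotes a large constant of the same kind, which may change from line to line. The finite set of primes $S$ is enlarged finitely many times, so that all fixed objects have good models over $\ZZ[1/S]$.

\section{Background}

\subsection{Geometry}
Restriction of scalars to $\QQ$ preserves our hypotheses. By \cite[\S\S2--4]{Lou}, it also preserves heights, the invariants $\rho,a,b$, and Peyre's constant, and the construction there takes smooth metrics to smooth metrics. So from now on $k=\QQ$.

We have $G=T\times N$ with $T$ a torus and $N$ unipotent, and every closed subgroup of $G$ is the product of its intersections with $T$ and $N$. Fix $x_0\in U(\QQ)$. The part of its stabilizer in $T$ is central, so it acts trivially, and we divide it out. Then
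\[
U=T\times V,\qquad V=N_\emptyset\backslash N,
\]
for a subgroup $N_\emptyset\subseteq N$. We also write $x_0$ for the base point of $V$. The variety $V$ is an affine space, $V(\QQ)=x_0N(\QQ)$, and $N\to V$ has a section $\sigma$ with $\sigma(x_0)=1$.

As $U$ is affine, $X\setminus U$ is a divisor. Let $(D_j)_{j\in J}$ be its components over $\QQ$, and let $k_j$ be the algebraic closure of $\QQ$ in the function field of $D_j$. Let $M$ be the geometric character group of $T$, let $M_0$ be its Galois invariants, and let $\Pi$ be the free group on the geometric boundary components. Taking divisors gives exact sequences
\begin{equation}\label{exact}
0\to M\to\Pi\to\Pic(\overline X)\to0,\qquad
0\to M_0\to\ZZ^J\to\Pic(X)\to H^1(\QQ,M)\to0,
\end{equation}
and $\Pic(\overline X)$ is torsion-free. Put $W=M_0\otimes\RR\subseteq\RR^J$ and $r=\dim W$, so that $\rho=|J|-r$. Since $X$ has no nonconstant regular functions, $W\cap\RR_{\ge0}^J=0$. By the Borel fixed point theorem, the pseudo-effective cone is the image of $\RR^J_{\ge0}$; cf.~\cite[Proposition~1.1]{TT}.

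Let $\omega=\omega_T\wedge\omega_V$ be a $G$-invariant top form on $U$. Write $-\operatorname{div}(\omega)=\sum_jd_jD_j$ and $d=(d_j)$.

\begin{lemma}
We have $d_j\ge1$ for all $j$.
\end{lemma}

\begin{proof}
Take a complete flag $(\nn^a)$ in $\nn=\operatorname{Lie}N$ with $[\nn,\nn^a]\subseteq\nn^{a+1}$. For each $a$ with $\nn_\emptyset\cap\nn^a=\nn_\emptyset\cap\nn^{a+1}$, where $\nn_\emptyset=\operatorname{Lie}N_\emptyset$, pick a vector in $\nn^a\setminus\nn^{a+1}$. These vectors span a complement to every conjugate of $\nn_\emptyset$. With a basis of $\operatorname{Lie}T$, they give vector fields on $X$ that frame the tangent bundle of $U$. Their wedge product is $\omega^{-1}$ times a $T$-invariant unit, that is, times a constant. It vanishes along $D_j$, because all the fields are tangent to $D_j$.
\end{proof}

\subsection{Heights}
Choose smooth adelic metrics on the bundles $\mathcal O(D_j)$. Let $H_{j,v}$ be the reciprocal of the $v$-adic norm of the canonical section. For $z\in\CC^J$, put
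\[
H_v(z,x)=\prod_jH_{j,v}(x)^{z_j},\qquad H=\prod_vH_v,\qquad \mathfrak D_v=\prod_jH_{j,v}.
\]
We arrange that
\begin{equation}\label{compatible}
H_v(\lambda,(t,x'))^{-1}=|\lambda(t)|_v\quad(\lambda\in M_0),\qquad H_v(d,x)=\|\omega\|_v(x),
\end{equation}
where $\|\cdot\|_v$ is dual to the given anticanonical metric. This is possible: for any initial choice, the relations hold up to smooth positive factors at finitely many places, and these can be absorbed into the $H_{j,v}$ because $d\notin W$. Thus $\mathsf H(x)=H(d,x)$. The local Tamagawa measure on $X(\QQ_v)$ is
\[
\tau_v=H_v(d,\cdot)^{-1}|\omega|_v.
\]
For $p\notin S$, the metrics come from a smooth model $\mathscr X$. So $H_{j,p}\ge1$, with equality on $U(\ZZ_p)$, and $\tau_p$ is the canonical measure on $\mathscr X(\ZZ_p)$.

\begin{lemma}\label{heights}
The following hold.
\begin{enumerate}
\item The $H_{j,p}$ are invariant under a compact open subgroup $K_{T,p}\times K_p$ of $T(\QQ_p)\times N(\QQ_p)$, equal to $T(\ZZ_p)\times N(\ZZ_p)$ for $p\notin S$.
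\item The derivative of $\log H_{j,\infty}$ along any element of $\operatorname{Lie}G(\RR)$ extends smoothly to $X(\RR)$.
\item There exists $\epsilon_0>0$ such that $\int\mathfrak D_v^{\epsilon_0}\,d\tau_v\ll1$, uniformly in $v$.
\item If $F$ is a fixed regular function on $U$, then $|F|_v\ll\mathfrak D_v^C$, uniformly in $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard; cf.~\cite{CLT2,CLT3}. Since $D_j$ is $G$-stable, $H_{j,v}(xg)/H_{j,v}(x)$ extends to a smooth function on $X(\QQ_v)\times G(\QQ_v)$, equal to $1$ at $g=1$ and on integral points for $v\notin S\cup\{\infty\}$. This gives (1) and (2), as $X(\QQ_v)$ is compact. For (3), pull back to a log resolution of the boundary, spread out over $\ZZ[1/S]$. For small $\epsilon_0$, the integrand is locally bounded by a monomial in the coordinates with all exponents at least $-1/2$. For (4), view $F$ as a section of $\mathcal O(C\sum_jD_j)$.
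\end{proof}

\subsection{Peyre's constant}
Write $L^*(1,\cdot)$ for the leading coefficient of an Artin $L$-function at $1$. On $X(\ad)$, let
\[
\tau=L^*(1,\Pic\overline X)\,\tau_\infty\prod_pL_p(1,\Pic\overline X)^{-1}\tau_p.
\]
Let $\alpha(X)=\int e^{\langle K_X,u\rangle}\,du$, where $u$ runs over the dual of the pseudo-effective cone and the lattice dual to $\Pic(X)$ has covolume $1$. Let $\beta(X)=\#H^1(\QQ,\Pic\overline X)$. The constant of \cite{Pey,BT} is
\begin{equation}\label{peyre}
\frac{\alpha(X)\,\beta(X)\,\tau(\overline{X(\QQ)})}{(\rho-1)!}>0.
\end{equation}

We give $V(\ad)$, $N(\ad)$, $N_\emptyset(\ad)$ and $T(\ad)$ their Tamagawa measures. On $T$, the local factors are $L_p(1,M)|\omega_T|_p$ and $L^*(1,M)^{-1}|\omega_T|_\infty$. The product measure $dx$ on $U(\ad)$ gives $U(\ZZ_p)$ volume $1$ for $p\notin S$.

Let $A(T)$ be the quotient of $\prod_vT(\QQ_v)$ by the closure of $T(\QQ)$, and let $\mathrm{Sha}(T)$ be the Tate--Shafarevich group. We use Ono's formula \cite{Ono} for the Tamagawa number of $T$, and two results of Voskresenski\u\i\ and Sansuc \cite[\S\S8--9]{San}, applied to $U\cong T\times\mathbb G_a^{\dim V}$:
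\begin{equation}\label{torus}
\tau(T)=\frac{\#H^1(\QQ,M)}{\#\mathrm{Sha}(T)},\qquad \beta(X)=\#A(T)\cdot\#\mathrm{Sha}(T),\qquad \overline{U(\QQ)}=\overline{X(\QQ)}.
\end{equation}
The last equality holds because $U(\QQ)$ is dense in the Brauer--Manin set of $X$.

\subsection{Torus characters}
Let $A_T$ be the identity component of the real points of the maximal split subtorus of $T$. Let $\mathcal U$ be the character group of the compact group $T(\ad)/T(\QQ)A_T\prod_pK_{T,p}$. For $\chi\in\mathcal U$, let $\|\chi\|$ be the norm of the differential of $\chi_\infty$. The number of $\chi$ with $\|\chi\|\le R$ grows polynomially in $R$.

Dual to $M\to\Pi$ is a surjection
\[
\pi\colon T'=\prod_j\operatorname{Res}_{k_j/\QQ}\mathbb G_m\to T,
\]
whose kernel is a torus. Write $\chi\circ\pi=(\chi_j)_j$. Each $\chi_j$ is a Hecke character of $k_j$, of bounded conductor and trivial on the diagonal $\RR_{>0}$. So $L(1+z_j,\chi_j)$ is entire unless $\chi_j=1$. By the convexity bound,
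\begin{equation}\label{convexity}
z_jL(1+z_j,\chi_j)\ll(1+|z_j|+\|\chi\|)^C\qquad(\Re(z_j)\ge-1/8).
\end{equation}
Our main object is the series
\[
\Zt(z,\chi)=\sum_{x'\in V(\QQ)}\int_{T(\ad)}\chi(t)\,H(d+z,(t,x'))^{-1}\,dt.
\]
When $T=1$, it is the multivariable height zeta function itself.

\subsection{Polar combinatorics}
The next lemma is a form of \cite[Th\'eor\`eme~3.1.14]{CLT1}. We include a short proof. Let $dy$ give $M_0\subseteq W$ covolume $1$, and let $du$ give $W^\perp\cap\ZZ^J$ covolume $1$. Put
\[
\alpha_0=\int_{W^\perp\cap\RR_{\ge0}^J}e^{-d\cdot u}\,du.
\]
The cone here has dimension $\rho$, since $W\cap\RR_{\ge0}^J=0$.

\begin{lemma}\label{polar}
Let $F$ be holomorphic near the tube $\max_j|\Re(z_j)|\le\delta$. Suppose that on this tube $F(z+iy)\ll(1+|z|)^{A}(1+|y|)^{-|J|-1}$ for all $y\in W$, for some $A$. For small $\Re(s)>0$, let
\[
\mathscr S(s)=(2\pi)^{-r}\int_W\frac{F(sd+iy)}{\prod_j(sd_j+iy_j)}\,dy.
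\]
Then $s^\rho\mathscr S(s)$ extends holomorphically, with polynomial growth, to a strip $|\Re(s)|<\delta'$. Its value at $0$ is $\alpha_0F(0)$.
\end{lemma}

\begin{proof}
Let $\ell_1,\dots,\ell_\rho$ be a basis of the real linear forms vanishing on $W$. Put $\Theta(z)=\prod_a(C+\ell_a(z))^C$. For $C$ large, $F/\Theta\ll(1+|z|)^{-|J|-1}$ on the tube. By Fourier inversion and contour shifting, $F/\Theta$ is the Laplace transform of a continuous function $g$ on $\RR^J$ with $g(a)\ll\exp(-\delta\sum_j|a_j|)$.

For small $\Re(z_j)>0$, dividing by $\prod_jz_j$ replaces $g$ with $u\mapsto\int_{a\le u}g(a)\,da$, where inequalities are coordinatewise. Integrating a Fourier transform over $W$ amounts to integrating the original function over $W^\perp$. Since $\Theta$ is $W$-invariant,
\[
\mathscr S(s)=\Theta(sd)\int_{\RR^J}g(a)\,\mathcal X_a(s)\,da,\qquad
\mathcal X_a(s)=\int_{u\in W^\perp,\ u\ge a}e^{-s\,d\cdot u}\,du.
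\]

Let $v_a(b)$ be the volume of $\{u\in W^\perp:u\ge a,\ d\cdot u\le b\}$, so that $\mathcal X_a(s)=s\int_\RR e^{-sb}v_a(b)\,db$. Put $b_0=C(1+|a|)$. Then $v_a(b)=0$ for $b\le-b_0$, and $v_a(b)\ll(|a|+|b|)^\rho$ for all $b$. For $b\ge b_0$, the hyperplane $d\cdot u=b$ lies beyond every vertex of $\{u\in W^\perp:u\ge a\}$. So in this range $v_a(b)$ is a polynomial $p_a(b)=\sum_{m\le\rho}c_m(a)b^m$. By scaling, $c_\rho(a)=\alpha_0/\rho!$. By interpolation, $c_m(a)\ll(1+|a|)^\rho$. Hence
\[
\mathcal X_a(s)=\sum_{m\le\rho}\frac{m!\,c_m(a)}{s^m}+s\int_{-b_0}^{b_0}e^{-sb}\bigl(v_a(b)-\mathbf 1_{b\ge0}\,p_a(b)\bigr)\,db.
\]
The last term is entire and is $O(|s|\,b_0^Ce^{b_0|\Re(s)|})$. For small $|\Re(s)|$ we may therefore integrate against $g$. Finally, $\Theta(0)\int g=F(0)$.
\end{proof}

\subsection{Nilmanifolds}
Fix a lattice $\nn_\ZZ\subseteq\nn$, with $K_p=\exp(\nn_{\ZZ_p})$ for $p\notin S$. Put $K=\prod_pK_p$ and $\Gamma=N(\QQ)\cap K$. We use two standard facts about a unipotent group over $\QQ$: its rational points are dense in its finite adelic points, and its Tamagawa number is $1$. In particular, $N(\ad_f)/K=N(\QQ)/\Gamma$.

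Let $N'$ be a fixed $\QQ$-subgroup of $N$, with Lie algebra $\nn'$. Fix a rational Mal'cev basis $X_1,\dots,X_m$ of $\nn'$ adapted to the lower central series. In the coordinates $\exp(t_1X_1)\cdots\exp(t_mX_m)$, the group law is addition plus rational terms of degree at least $2$. So there is an integer $q_0$ such that, whenever $q_0\mid q$,
\[
\Lambda_q=\{\exp(qt_1X_1)\cdots\exp(qt_mX_m):t\in\ZZ^m\}
\]
is a lattice in $N'(\RR)$. For a function $F$ on $N'(\RR)/\Lambda_q$, let $\Lip(F)$ be $\sup|F|$ plus the supremum of $|F(\exp(\zeta)x)-F(x)|/|\zeta|$ over all $x$ and all $\zeta\in\nn'_\RR\setminus\{0\}$.

\begin{proposition}[Green--Tao]\label{greentao}
Fix $E\ge1$. Let $h(n)$ be a product of sequences of the form $\exp(\sum_{l=0}^E\zeta_ln^l)$, with arbitrary $\zeta_l\in\nn'_\RR$. Let $0<\Delta<1/(Cq)$. Then one of the following holds.
\begin{enumerate}
\item For all $F$, we have $\limsup_{n_1\to\infty}\bigl|\frac1{n_1}\sum_{n\le n_1}F(h(n))-\int F\bigr|\ll q\Delta\Lip(F)$, the integral being against the invariant probability measure.
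\item There is a nonzero linear form $\eta$ on $\nn'$, vanishing on $[\nn',\nn']$, such that the $q\eta(X_a)$ are integers of absolute value at most $\Delta^{-C}$, and $\eta(\log h(n))\bmod\ZZ$ is independent of $n\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use \cite[Theorem~1.16]{GT}, which says the following. Consider a filtered nilmanifold with a $\Delta^{-1}$-rational Mal'cev basis, and a polynomial sequence $h$. If $(h(n))_{n\le n_1}$ is not $\Delta$-equidistributed, then there is a nontrivial horizontal character $\eta$ of size at most $\Delta^{-C}$ such that $\eta(h(n))-\eta(h(n-1))$ lies within $\Delta^{-C}/n_1$ of an integer for all $n\le n_1$. Here $C$ depends only on the dimension and the degree of the filtration.

Take the filtration whose $i$th term is the $\lceil i/E\rceil$th term of the lower central series. Our $h$ is polynomial for it, since polynomial sequences form a group. The basis $(qX_a)$ for $\Lambda_q$ is $O(q)$-rational, and the Lipschitz norm it defines is $O(q\Lip(F))$. If $\Delta$-equidistribution holds for all large $n_1$, we get (1). Otherwise one of the finitely many possible $\eta$ occurs for arbitrarily large $n_1$, and we get (2).
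\end{proof}

\section{Polynomial arcs at the boundary}

For each $j$, choose an affine open subscheme $\mathscr W_j\subseteq\mathscr X$ that meets the boundary exactly in a dense smooth open subscheme $\mathscr D_j=\operatorname{Spec}R_j$ of the closure of $D_j$. We require that $\mathscr D_j$ be cut out by one function $\varpi$. We may assume that $\mathscr D_j$ is a scheme over $\mathcal O_{k_j}[1/S]$ with geometrically integral fibres.

Since $R_j$ is smooth over $\ZZ[1/S]$, the $\varpi$-adic completion of $\mathcal O(\mathscr W_j)$ is isomorphic to $R_j[[\varpi]]$. Fixing an isomorphism gives a point
\[
(t_j,x_j)\in T(R_j((\varpi)))\times V(R_j((\varpi))).
\]
This is a family of arcs transverse to $D_j$.

\begin{lemma}\label{arcs}
We have $\sigma(x_j)=g_j(1/\varpi)\,\kappa_j$, where $\kappa_j\in N(R_j[[\varpi]])$ and
\[
g_j(w)=\exp\Bigl(\sum_{l=1}^E\xi_{j,l}\,w^l\Bigr),\qquad\xi_{j,l}\in\nn_\ZZ\otimes R_j.
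\]
\end{lemma}

\begin{proof}
Induct along the lower central series. Given such a factorization modulo a central vector subgroup, lift both factors. The discrepancy is central and has coordinates in $R_j((\varpi))=\varpi^{-1}R_j[\varpi^{-1}]\oplus R_j[[\varpi]]$. Absorb its two parts into the two factors.
\end{proof}

\begin{definition}
Let $\mathfrak a_j\subseteq\nn$ be the smallest $\QQ$-subspace with $\xi_{j,l}\in\mathfrak a_j\otimes R_j$ for all $l$. For $I\subseteq J$, let $\nn_I$ be the Lie algebra generated by $\nn_\emptyset$ and the $\mathfrak a_j$ with $j\in I$. Let $N_I=\exp(\nn_I)$.
\end{definition}

Related subgroups appear in \cite[\S10]{TBTT}. We fix a Mal'cev basis $(X_a)$ of each $\nn_I$. We may assume that it is a basis of $\nn_I\cap\nn_{\ZZ[1/S]}$, and that $S$ contains all primes $p\le E$ and all prime factors of $q_0$.

\begin{proposition}\label{generate}
We have $N_J=N$.
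\end{proposition}

\begin{proof}
Otherwise the affine space $N_J\backslash N$ carries a nonconstant regular function $F$. View $F$ as a function on $N$ and on $U$. As $g_j$ takes values in $N_J$, we have $F(x_j)=F(\kappa_j)\in R_j[[\varpi]]\otimes\QQ$. So $F$ has no pole along any $D_j$. This is impossible on the smooth projective variety $X$.
\end{proof}

For $p\notin S$, the set $\mathscr D_j(\ZZ_p)$ is a disjoint union of sets $\mathscr D_\pp(\ZZ_p)$, indexed by the primes $\pp\mid p$ of $k_j$ of degree one. We give each the canonical measure, scaled to have mass $1$. By Lang--Weil,
\begin{equation}\label{langweil}
\#\mathscr D_\pp(\FF_p)=p^{\dim X-1}(1+O(p^{-1/2})).
\end{equation}
For $u\in\mathscr D_\pp(\ZZ_p)$, write $\xi_{j,l}(u)$ and $g_j(u,w)$ for the specializations at $u$.

\begin{lemma}\label{rare}
Let $j\in I$. Let $\eta$ be a linear form on $\nn_I$ that is nonzero on $\mathfrak a_j$, such that the $\eta(X_a)$ are integers of absolute value at most $\Upsilon$. Let $\mm$ be a product of degree one primes of $k_j$, with squarefree norm $m$ prime to $S$. Choose $u_\pp\in\mathscr D_\pp(\ZZ_p)$ independently for $\pp\mid\mm$. The probability that $\eta(\xi_{j,l}(u_\pp))\in p\ZZ_p$ for all $l$ and all $\pp\mid\mm$ is $O(\Upsilon^Cm^{-1/2})$.
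\end{lemma}

\begin{proof}
As $\eta$ and $l$ vary, the functions $\eta(\xi_{j,l})$ lie in a fixed finite-dimensional $k_j$-subspace of $R_j\otimes\QQ$. Fix a basis. After enlarging $S$, independently of $\eta$, this basis lies in $R_j$ and stays linearly independent modulo every prime of $k_j$ outside $S$. We may also assume that the coefficients of the $\eta(\xi_{j,l})$ in this basis are $S$-integral.

For some $l$, the function $\eta(\xi_{j,l})$ has a nonzero coefficient $c\in k_j$. This $c$ has bounded denominator and conjugates of size $O(\Upsilon)$. So the primes $\pp\mid\mm$ dividing $c$ have total norm $O(\Upsilon^C)$. For every other $\pp$, our function reduces to a nonzero function of bounded degree on a geometrically integral variety. It vanishes with probability $O(1/p)$. Multiply these bounds, and use $\prod_{p\mid m}C\ll m^{1/2}$.
\end{proof}

\section{Non-archimedean local calculations}

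Let $\mu_p=\mu_p(z,\chi)$ be the image of the measure $\chi_p(t)H_p(d+z,x)^{-1}dx_p$ on $U(\QQ_p)$ under the map
\[
x=(t,x')\mapsto\sigma(x')K_p\in N(\QQ_p)/K_p.
\]
For a coset $g\in N(\QQ_p)/K_p$, let $c(g)$ be the least value of $\max(1,|\log g'|_p)$ over $g'\in g$.

For a degree one prime $\pp\mid p$ of $k_j$ with $p\notin S$, let $\nu_\pp$ be the distribution of the coset
\[
g_j(u,n/p)K_p,\qquad u\in\mathscr D_\pp(\ZZ_p),\quad n\in\ZZ_p,
\]
where $u$ and $n$ are independent and uniform. It is a probability measure supported on $c(g)\le p^C$. Define measures $r_p=r_p(z,\chi)$ by $r_p=\mu_p$ for $p\in S$, and by
\begin{equation}\label{decomposition}
\mu_p=\delta_{K_p}+\sum_{j\in J}\ \sum_{\pp\mid p,\ \deg\pp=1}\chi_j(\pp)\,p^{-1-z_j}\,\nu_\pp+r_p
\end{equation}
for $p\notin S$. Here $\delta_{K_p}$ is the unit mass at the trivial coset. Separating transverse contacts from the rest is standard (cf.~\cite{CLT2,TBTT}). What we need in addition is the polynomial form of $\nu_\pp$.

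\begin{proposition}\label{local}
There exist $\delta,\kappa>0$ such that each $r_p(g)$ is holomorphic on $\Re(z_j)>-\delta$, and there
\[
\sum_g|r_p(g)|\,(p\,c(g))^\kappa\ll p^{-9/8},
\]
uniformly in $p$, $\chi$ and $\Im(z)$.
\end{proposition}

\begin{proof}
Up to a bounded normalizing factor, $H_p(d+z,x)^{-1}dx_p$ is $H_p(z,x)^{-1}\tau_p$. By Lemma~\ref{heights}(4), $c(\sigma(x')K_p)\ll\mathfrak D_p(x)^C$. Take $\delta$ and $\kappa$ so small that
\begin{equation}\label{majorant}
|H_p(z,x)^{-1}|\,c(\sigma(x')K_p)^\kappa\ll\mathfrak D_p(x)^{\epsilon_0/4}.
\end{equation}
With Lemma~\ref{heights}(3), this proves holomorphy and settles the case $p\in S$.

Let $p\notin S$. The set $U(\ZZ_p)$ contributes exactly $\delta_{K_p}$ to $\mu_p$.

Next consider points of $\mathscr X(\ZZ_p)$ that reduce into $\mathscr D_\pp(\FF_p)$. They correspond to continuous homomorphisms $R_j[[\varpi]]\to\ZZ_p$, that is, to pairs $(u,\varpi)\in\mathscr D_\pp(\ZZ_p)\times p\ZZ_p$. This bijection is compatible with reduction modulo every power of $p$, so it preserves canonical measures. Restrict to $\varpi=p/n$ with $n\in\ZZ_p^\times$. Then:
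\begin{itemize}
\item $H_p(z,x)=p^{z_j}$.
\item $t\in e_\pp(p)T(\ZZ_p)$, where the cocharacter $e_\pp$ sends $\lambda\in M$ to its order along the geometric component labelled by $\pp$. So $\chi_p(t)=\chi_j(\pp)$.
\item $\sigma(x')K_p=g_j(u,n/p)K_p$, since $\kappa_j$ specializes to an element of $K_p$.
\end{itemize}
By \eqref{langweil}, this set has measure $p^{-1}(1+O(p^{-1/2}))$ for $L_p(1,M)\tau_p$. Allowing $n\in p\ZZ_p$ changes the distribution of the coset by $O(1/p)$ in total variation. So the set contributes the $\pp$-term of \eqref{decomposition}, up to a measure of total variation $O(p^{-3/2+\delta})$ supported on $c(g)\le p^C$.

Every remaining point either has $\varpi\in p^2\ZZ_p$ for some $j$, or reduces into a fixed closed subset of codimension at least $2$. These points have $\tau_p$-measure $O(p^{-2})$. By H\"older's inequality and Lemma~\ref{heights}(3), the integral of \eqref{majorant} over them is $O(p^{-3/2})$. The proposition follows once $\delta+C\kappa\le3/8$.
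\end{proof}

We now multiply out \eqref{decomposition}. An \emph{exceptional datum} $b$ consists of a finite set of primes $S_b\supseteq S$ and cosets $b_p\in N(\QQ_p)/K_p$ for $p\in S_b$. Put
\[
r(b)=\prod_{p\in S_b}r_p(b_p),\qquad|b|=\prod_{p\in S_b}p\,c(b_p).
\]
By Proposition~\ref{local},
\begin{equation}\label{exceptional}
\sum_b|r(b)|\,|b|^\kappa\ll1\qquad(\Re(z_j)>-\delta).
\end{equation}
The same proof gives \eqref{exceptional} with $|r(b)|$ replaced by its supremum over $z$ in a compact set, so the series below converge locally uniformly.

Call a tuple $\mm=(\mm_j)$ \emph{admissible} for $b$ if each $\mm_j$ is a product of degree one primes of $k_j$, and the product of the norms $m_j$ is squarefree and prime to $S_b$. Let $\nu_{b,\mm}$ be the probability measure on $N(\ad_f)/K$ whose $p$-component is the point mass at $b_p$ for $p\in S_b$, is $\nu_\pp$ if $p$ lies below some $\pp\mid\mm_j$, and is $\delta_{K_p}$ otherwise. For $\Re(z_j)>0$, the measure $\mu=\prod_p\mu_p$ has finite total variation, and
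\begin{equation}\label{expansion}
\mu=\sum_b\sum_\mm r(b)\prod_{j\in J}\frac{\chi_j(\mm_j)}{m_j^{1+z_j}}\;\nu_{b,\mm},
\end{equation}
where $\mm$ runs over admissible tuples.

\section{Nilmanifold endgame}

\subsection{The archimedean factor}
Write $g=h(g)\sigma(x_0g)$ for $g\in N(\RR)$, with $h(g)\in N_\emptyset(\RR)$. Choose nonnegative functions $\psi\in C_c^\infty(N_\emptyset(\RR))$ and $\phi\in C_c^\infty(N(\RR))$ of integral $1$. Put
\[
\theta_0(g)=\psi(h(g)),\qquad\theta(g)=\int_{N(\RR)}\theta_0(gg')\phi(g')\,dg'.
\]
Then $\int_{N_\emptyset(\RR)}\theta(hg)\,dh=1$ for all $g$. To a function $f$ on $V(\RR)$ we attach
\[
\widetilde f(g)=f(x_0g)\,\theta(g),\qquad\Phi(g\Gamma)=\vol(N(\RR)/\Gamma)\sum_{\lambda\in\Gamma}\widetilde f(g\lambda).
\]
Let $\Phi_{z,\chi}$ be the function attached to
\[
f(x')=\int_{T(\RR)}\chi_\infty(t)\,H_\infty(d+z,(t,x'))^{-1}\,dt.
\]
For a small fixed $\vartheta>0$, we use the H\"older norm
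\[
\|\Phi\|=\sup|\Phi|+\sup_{x,\ 0<|\zeta|\le1}|\zeta|^{-\vartheta}\,|\Phi(\exp(\zeta)x)-\Phi(x)|.
\]

\begin{lemma}\label{holder}
If $\delta$ and $\vartheta$ are small, then $\Phi_{z,\chi}$ is holomorphic in $z$ on $\Re(z_j)>-\delta$. For all integers $A\ge0$ and all $y\in W$,
\[
\|\Phi_{z+iy,\chi}\|\ll_A\mathcal B:=(1+|z|)^{2A+1}(1+|y|+\|\chi\|)^{-2A}.
\]
\end{lemma}

\begin{proof}
Let $f^\sharp$ be the function $f$ for the parameters $(\Re(z),1)$. By \eqref{compatible}, shifting $z$ by $iy$ twists $\chi_\infty$ by a character. The twisted character has differential of size $\gg|y|+\|\chi\|$, because $\chi$ is trivial on $A_T$. Integrate by parts $2A$ times in $t$, using Lemma~\ref{heights}(2). We find that $f$ and its first derivatives along $\nn$ are $O(\mathcal Bf^\sharp)$.

Fix a compact neighbourhood $\Omega$ of $1$ in $N(\RR)$. Lemma~\ref{heights}(2) also gives $f^\sharp(x'g')\asymp f^\sharp(x')$ for $g'\in\Omega$. Put $\theta^\sharp(g)=\int_{\Omega'}\theta_0(gg')\,dg'$ for a large compact set $\Omega'$. Let $\nabla$ denote the gradient with respect to left-invariant vector fields. Then
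\[
\sup_{g'\in\Omega^{-1}\Omega}\bigl(|\widetilde f|+|\nabla\widetilde f|\bigr)(gg')\ll\mathcal B\,f^\sharp(x_0g)\,\theta^\sharp(g).
\]
Write $\langle g\rangle=1+|\log g|$. On the support of $\theta^\sharp$ we have $\langle g\rangle\ll\langle\sigma(x_0g)\rangle^C$, and $\int\theta^\sharp(hg)\,dh\ll1$. So by Lemma~\ref{heights}(3) and (4), the function $f^\sharp(x_0g)\theta^\sharp(g)\langle g\rangle^{\kappa'}$ is integrable on $N(\RR)$ for small $\kappa'>0$. The sets $g\lambda\Omega$, for $\lambda\in\Gamma$, have bounded overlap. Thus, for $g$ in a fixed compact set and some $\kappa''>0$,
\begin{equation}\label{tail}
\sum_{\lambda\in\Gamma}\langle\lambda\rangle^{\kappa''}\sup_{g'\in\Omega}\bigl(|\widetilde f|+|\nabla\widetilde f|\bigr)(g\lambda g')\ll\mathcal B.
\end{equation}
This gives convergence, holomorphy and the supremum bound.

Finally, $\exp(\zeta)g\lambda=g\lambda\exp(\Ad(g\lambda)^{-1}\zeta)$, and $|\Ad(g\lambda)^{-1}\zeta|\ll|\zeta|\langle\lambda\rangle^C$. For $\langle\lambda\rangle\le|\zeta|^{-1/2C}$ and small $\zeta$, use the mean value theorem and \eqref{tail}. For the other $\lambda$, bound the two tails separately by \eqref{tail}. Together these give the H\"older bound.
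\end{proof}

For $I\subseteq J$ and $g\in N(\ad_f)/K$, pick $\gamma\in N(\QQ)\cap gK$. The orbit $N_I(\RR)\gamma\Gamma$ in $N(\RR)/\Gamma$ is compact and does not depend on $\gamma$. Let $\Av_I(g)$ be the average of $\Phi$ over this orbit, for the invariant probability measure. Since $N_I(\QQ)$ is dense in $N_I(\ad_f)$, the function $\Av_I$ is left $N_I(\ad_f)$-invariant. By Proposition~\ref{generate}, $\Av_J$ is the constant $\int_{V(\RR)}f$.

\begin{lemma}\label{unfold}
For every $K$-orbit $O=x_0gK\subseteq V(\ad_f)$, we have
\[
\sum_{x'\in V(\QQ)\cap O}f(x')=\vol(O)\,\Av_\emptyset(g).
\]
Hence for $\Re(z_j)>0$, the series $\Zt(z,\chi)$ converges absolutely and equals $\int\Av_\emptyset\,d\mu$, where $\Phi=\Phi_{z,\chi}$.
\end{lemma}

\begin{proof}
Density of $N_\emptyset(\QQ)$ in $N_\emptyset(\ad_f)$ gives $V(\QQ)\cap O=x_0\gamma\Gamma$. Put $\Lambda=N_\emptyset(\RR)\cap\gamma\Gamma\gamma^{-1}$. Unfolding shows that the sum equals
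\[
\int_{N_\emptyset(\RR)/\Lambda}\ \sum_{\lambda\in\Gamma}\widetilde f(h\gamma\lambda)\,dh=\frac{\vol(N_\emptyset(\RR)/\Lambda)}{\vol(N(\RR)/\Gamma)}\,\Av_\emptyset(g).
\]
Both Tamagawa numbers are $1$. So the ratio is $\vol(K)/\vol(N_\emptyset(\ad_f)\cap\gamma K\gamma^{-1})$, which is $\vol(O)$. Summing over $O$ gives the second claim.
\end{proof}

\subsection{Equidistribution}
For admissible $(b,\mm)$ and $I\subseteq J$, let
\[
A_I(b,\mm)=\int\Av_I\,d\nu_{b,\mm}.
\]
If $j\in I$ and $\pp\mid\mm_j$, then $\nu_\pp$ is supported on $N_I(\QQ_p)K_p$. So $A_I(b,\mm)$ does not depend on the $\mm_j$ with $j\in I$. The following estimate is the heart of the paper.

\begin{proposition}\label{equidistribution}
There exist $\kappa_1>0$ and $C_1\ge1$ with the following property. Let $I,I'\subseteq J$ be disjoint, with $I'\ne\emptyset$. Put
\[
Y=\min_{j\in I'}m_j,\qquad Q=|b|\prod_{j\notin I\cup I'}m_j.
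\]
Then for every $\Phi$,
\[
A_I(b,\mm)-A_{I\cup I'}(b,\mm)\ll\|\Phi\|\,Q^{C_1}\,Y^{-\kappa_1}.
\]
\end{proposition}

\begin{proof}
We may assume $\mm_j=(1)$ for $j\in I$. Put $N'=N_{I\cup I'}$ and $m=\prod_{j\in I'}m_j$. Condition on the components of the random coset at all $p\nmid m$. Let $\gamma\in N(\QQ)$ represent these components, and the trivial coset at each $p\mid m$. It suffices to compare $\Av_{I\cup I'}(\gamma)$ with the average of $\Av_I$ over the components at $p\mid m$.

\emph{Step 1: A lattice.}
At each $p$, the coset $\gamma K_p$ has a representative $g$ with $\|\Ad(g^{-1})\|_p\ll c(\gamma K_p)^C$. So there is a multiple $q\ll Q^C$ of $q_0$, prime to $m$, such that
\begin{equation}\label{level}
\Lambda_q\subseteq\gamma\Gamma\gamma^{-1},\qquad\exp(q\,\nn_{\ZZ_p})\subseteq\gamma K_p\gamma^{-1}\quad\text{for all }p.
\end{equation}
Thus $F(h)=\Phi(h\gamma\Gamma)$ is a function on $N'(\RR)/\Lambda_q$, and $\int F=\Av_{I\cup I'}(\gamma)$.

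\emph{Step 2: A polynomial sequence.}
Condition further on $u=(u_\pp)$, where $\pp\mid\mm_j$ and $j\in I'$. By the Chinese remainder theorem, choose $\Xi_1,\dots,\Xi_E\in\nn'$ such that $\Xi_l\in q\,\nn_{\ZZ_p}$ for all $p\nmid m$, and
\[
\Xi_l\equiv p^{-l}\,\xi_{j,l}(u_\pp)\pmod{p^C\nn_{\ZZ_p}}
\]
whenever $\pp\mid\mm_j$ lies over $p\mid m$. Put $\ell(n)=\exp(\sum_l\Xi_ln^l)\in N'(\QQ)$.

For $p\mid m$ we have $\ell(n)\gamma K_p=g_j(u_\pp,n/p)K_p$, and this coset depends only on $n\bmod p^C$. For $p\nmid m$ we have $\ell(n)\gamma K_p=\gamma K_p$, by \eqref{level}. So, given $u$, our random coset is distributed exactly as $\ell(n)\gamma K$, with $n$ uniform modulo $m^C$.

Choose a lattice in $N_I(\RR)$ that fixes each of the finitely many points $\ell(n)\gamma\Gamma$. Let $\mathcal F$ be a fundamental domain for it, with Haar measure of mass $1$. Fix $\zeta\in\nn_I\otimes\RR$ whose coordinates in a rational basis, together with $1$, are linearly independent over $\QQ$. The measure on an $N_I(\RR)$-orbit is invariant under $\exp(n\zeta)$. So the conditional average of $\Av_I$ is
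\begin{equation}\label{average}
\lim_{n_1\to\infty}\int_{\mathcal F}\frac1{n_1}\sum_{n\le n_1}F(h(n))\,dh',\qquad h(n)=\exp(n\zeta)\,h'\,\ell(n).
\end{equation}

\emph{Step 3: Obstructions are rare.}
Let $0<\Delta<1/(Cq)$. Suppose that alternative (2) of Proposition~\ref{greentao} holds for some $h'$, with linear form $\eta$. Then
\[
n\,\eta(\zeta)+\sum_l\eta(\Xi_l)\,n^l\in\ZZ\qquad(n\ge0).
\]
Since $\eta$ and the $\Xi_l$ are rational, $\eta(\zeta)\in\QQ$. So $\eta$ vanishes on $\nn_I$. Now $\eta$ is nonzero and kills commutators, while $\nn'$ is generated by $\nn_I$ and the $\mathfrak a_j$ with $j\in I'$. Hence $\eta$ is nonzero on $\mathfrak a_j$ for some $j\in I'$.

The polynomial $\sum_l\eta(\Xi_l)n^l$ is integer-valued. So its coefficients are integral at every $p\mid m$, as such $p$ exceed $E$. The form $\eta$ is also integral at these $p$, because $\gcd(q,m)=1$. It follows that
\[
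q\,\eta(\xi_{j,l}(u_\pp))\in p\ZZ_p\qquad\text{for all $l$ and all }\pp\mid\mm_j.
\]
This condition does not involve $h'$. There are $O(\Delta^{-C})$ possible forms $q\eta$. By Lemma~\ref{rare}, the set of $u$ for which an obstruction can occur has probability $O(\Delta^{-C}Y^{-1/2})$.

\emph{Step 4: Conclusion.}
Convolve $\Phi$ on the left with a bump function at scale $\epsilon<1$. This changes $\Phi$ by $O(\epsilon^\vartheta\|\Phi\|)$, and makes $\Lip(F)\ll\epsilon^{-1}\|\Phi\|$. For unobstructed $u$, apply Proposition~\ref{greentao}(1) to \eqref{average} for each $h'$. For the other $u$, use the trivial bound. Altogether,
\[
A_I-A_{I\cup I'}\ll\|\Phi\|\,\bigl(\epsilon^\vartheta+q\Delta/\epsilon+\Delta^{-C}Y^{-1/2}\bigr).
\]
Take $\Delta=Y^{-1/4C}$ and $\epsilon=\Delta^{1/2}$. If this $\Delta$ violates $\Delta<1/(Cq)$, then the proposition holds trivially.
\end{proof}

There is no averaging over $\mm$ in Proposition~\ref{equidistribution}. We record one consequence, which is not needed later.

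\begin{corollary}\label{primes}
Suppose $T=1$. Let $\pp_j$ be degree one primes of the $k_j$, with distinct norms $p_j\notin S$. Let $O\subseteq U(\ad_f)$ consist of the points that meet the boundary at each $p_j$ with total multiplicity one, on the component labelled by $\pp_j$, and that lie in $x_0K_p$ at all other $p$. Then for some $\kappa_2>0$ and all $f\in C_c^\infty(U(\RR))$,
\[
\sum_{x\in U(\QQ)\cap O}f(x)=\vol(O)\Bigl(\int f+O_f\bigl((\min_jp_j)^{-\kappa_2}\bigr)\Bigr).
\]
\end{corollary}

\begin{proof}
As in the proof of Proposition~\ref{local}, the distribution induced by $O$ at $p_j$ is within $O(1/p_j)$ of $\nu_{\pp_j}$. Apply Lemma~\ref{unfold}, and then Proposition~\ref{equidistribution} with $I=\emptyset$ and $I'=J$.
\end{proof}

\subsection{Continuation}
Define the mixed differences
\[
B_I(b,\mm)=\sum_{I\subseteq I''\subseteq J}(-1)^{|I''\setminus I|}A_{I''}(b,\mm).
\]
Then $B_I$ does not depend on the $\mm_j$ with $j\in I$. By M\"obius inversion,
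\begin{equation}\label{mobius}
A_{I_0}=\sum_{I\supseteq I_0}B_I\qquad(I_0\subseteq J).
\end{equation}

\begin{lemma}\label{differences}
There exists $\kappa_3>0$ such that $B_I(b,\mm)\ll\|\Phi\|\,|b|^{\kappa/2}\prod_{j\notin I}m_j^{-\kappa_3}$ for all $I$.
\end{lemma}

\begin{proof}
The case $I=J$ is trivial. Otherwise let $Y_1=\max_{j\notin I}m_j$, and put
\[
e=\min\Bigl(\frac12,\ \frac{\kappa_1}{2C_1(|J|+1)}\Bigr).
\]
If $Y_1=1$ or $|b|>Y_1^{e^{|J|+1}}$, then the trivial bound $B_I\ll\|\Phi\|$ suffices. So assume neither holds.

By the pigeonhole principle, there is $Y_0=Y_1^{e^l}$, with $0\le l\le|J|$, such that no $m_j$ with $j\notin I$ lies strictly between $Y_0^e$ and $Y_0$. Let $I'=\{j\notin I:m_j\ge Y_0\}$, a nonempty set. For each $I''\supseteq I$ not containing $I'$, apply Proposition~\ref{equidistribution} to $I''$ and $I'\setminus I''$. There $Q\le Y_0^{e(|J|+1)}$ and $Y\ge Y_0$. So for all $I''\supseteq I$,
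\[
A_{I''}=A_{I''\cup I'}+O(\|\Phi\|\,Y_0^{-\kappa_1/2}).
\]
The alternating sum of the $A_{I''\cup I'}$ vanishes, because $I'$ is nonempty and disjoint from $I$.
\end{proof}

\begin{theorem}\label{continuation}
There exists $\delta>0$ such that for all $\chi\in\mathcal U$ and $\Re(z_j)>0$,
\begin{equation}\label{formula}
\Zt(z,\chi)=\sum_{I\subseteq J}h_I(z,\chi)\prod_{j\in I}L(1+z_j,\chi_j),
\end{equation}
where each $h_I$ is holomorphic and $O(\|\Phi_{z,\chi}\|)$ on $\Re(z_j)>-\delta$. The term $I=J$ equals
\[
\mathsf V(z,\chi)=\int_{U(\ad)}\chi(t)\,H(d+z,x)^{-1}\,dx.
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{unfold}, \eqref{expansion} and \eqref{mobius},
\[
\Zt(z,\chi)=\sum_I\sum_b\sum_\mm r(b)\,B_I(b,\mm)\prod_{j\in J}\frac{\chi_j(\mm_j)}{m_j^{1+z_j}}.
\]
Fix $I$, $b$ and $(\mm_j)_{j\notin I}$. Let $m$ be the product of the primes in $S_b$ and of the $m_j$ with $j\notin I$. Since $B_I$ is now constant, the sum over $(\mm_j)_{j\in I}$ is the Euler product
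\[
\prod_{p\nmid m}\Bigl(1+\sum_{j\in I}\ \sum_{\pp\mid p,\ \deg\pp=1}\frac{\chi_j(\pp)}{p^{1+z_j}}\Bigr)=\mathcal E_I(z,\chi;m)\prod_{j\in I}L(1+z_j,\chi_j).
\]
On $\Re(z_j)>-1/8$, the local factors of $\mathcal E_I$ are $1+O(p^{-7/4})$ for $p\nmid m$, and $1+O(p^{-7/8})$ for $p\mid m$. So $\mathcal E_I$ is holomorphic and $O_\epsilon(m^\epsilon)$ there. This gives \eqref{formula}, with
\[
h_I(z,\chi)=\sum_b\ \sum_{(\mm_j)_{j\notin I}}r(b)\,B_I(b,\mm)\,\mathcal E_I(z,\chi;m)\prod_{j\notin I}\frac{\chi_j(\mm_j)}{m_j^{1+z_j}}.
\]
Shrink $\delta$ so that $\delta<\kappa_3/2$. By Lemma~\ref{differences} and \eqref{exceptional}, this series converges absolutely and locally uniformly on $\Re(z_j)>-\delta$, and is $O(\|\Phi_{z,\chi}\|)$. Finally $B_J=A_J=\int_{V(\RR)}f$. So the term $I=J$ is $\int_{V(\RR)}f$ times the total mass of $\mu$, which is $\mathsf V(z,\chi)$.
\end{proof}

\section{Final reductions}

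We use the standard Tauberian theorem in the following form (cf.~\cite[Appendix~A]{CLT1}). Suppose that a series $\sum_x\mathsf H(x)^{-s}$ converges for $\Re(s)>a>0$ and continues to $\Re(s)>a-\delta$, with polynomial growth and a single pole, at $a$, of order $b$ and leading coefficient $c$. Then for some $\delta'>0$, the counting function is $B^aP(\log B)+O(B^{a-\delta'})$, where $P$ has degree $b-1$ and leading coefficient $c/(a(b-1)!)$. One proves this by shifting contours against smooth majorants and minorants of the cutoff.

\begin{proof}[Proof of Theorem~\ref{main}]
Put
\[
F(z)=\sum_{\chi\in\mathcal U}\Zt(z,\chi)\prod_jz_j.
\]
By Theorem~\ref{continuation}, Lemma~\ref{holder} with $A$ large, and \eqref{convexity}, the function $F$ satisfies the hypotheses of Lemma~\ref{polar}, after shrinking $\delta$.

For $\Re(s)>0$, consider the function $t\mapsto\sum_{x'\in V(\QQ)}H((1+s)d,(t,x'))^{-1}$ on $T(\ad)$. It is integrable by Lemma~\ref{unfold}. By Lemma~\ref{heights}, the size of each term changes by a bounded factor under translation by a compact neighbourhood of $1$. So its periodization over $T(\QQ)$ converges locally uniformly and is continuous. By \eqref{compatible}, its Fourier coefficients are the $\Zt(sd+iy,\chi)$, and these are absolutely integrable over $(y,\chi)$. Poisson summation therefore gives
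\[
\sum_{x\in U(\QQ)}\mathsf H(x)^{-1-s}=\frac1{\tau(T)}\sum_{\chi\in\mathcal U}(2\pi)^{-r}\int_W\Zt(sd+iy,\chi)\,dy=\frac{\mathscr S(s)}{\tau(T)}.
\]
Lemma~\ref{polar} continues this past $s=0$, with coefficient $\alpha_0F(0)/\tau(T)$ at $s^{-\rho}$. It remains to evaluate this constant, which we do as for toric varieties \cite{BT}.

Only the term $I=J$ of \eqref{formula} contributes to $F(0)$, and only for those $\chi$ with $\chi\circ\pi=1$. For such $\chi$, Proposition~\ref{local} shows that the $p$-factor of $\mathsf V(z,\chi)$ is $(1+O(p^{-9/8}))\prod_j\zeta_{k_j,p}(1+z_j)$. By \eqref{exact}, $\prod_j\zeta_{k_j}=L(\cdot,M)L(\cdot,\Pic\overline X)$, factor by factor. So
\[
\lim_{z\to0}\mathsf V(z,\chi)\prod_jz_j=\int_{X(\ad)}\chi\,d\tau.
\]

We claim that $\pi(T'(\QQ_p))=T(\QQ_p)$ for $p\notin S$. Indeed, $T(\ZZ_p)=\pi(T'(\ZZ_p))$ by Lang's theorem and Hensel's lemma. For any $t\in T(\QQ_p)$, the point $(t,x_0)$ extends to $\mathscr X(\ZZ_p)$. Its intersection multiplicities with the geometric boundary components are the valuations of an element of $T'(\QQ_p)$, whose image lies in $tT(\ZZ_p)$. This proves the claim.

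The groups $\pi(T'(\QQ_v))$ are open, and $T'$ satisfies weak approximation. Hence $T(\QQ)\prod_v\pi(T'(\QQ_v))$ is the closure of $T(\QQ)$ in $\prod_vT(\QQ_v)$. So the automorphic characters with $\chi\circ\pi=1$ are exactly the characters of $A(T)$. Those that are nontrivial on $\prod_pK_{T,p}$ have $\int\chi\,d\tau=0$, since $\tau$ is invariant under this group. Orthogonality, weak approximation on $V$, and \eqref{torus} now give
\[
F(0)=\#A(T)\cdot\tau(\overline{X(\QQ)}).
\]
By \eqref{exact}, the lattice dual to $\Pic(X)$ has index $\#H^1(\QQ,M)$ in $W^\perp\cap\ZZ^J$. So $\alpha_0=\#H^1(\QQ,M)\,\alpha(X)$. Using \eqref{torus} again,
\[
\frac{\alpha_0F(0)}{\tau(T)}=\alpha(X)\,\beta(X)\,\tau(\overline{X(\QQ)})>0.
\]
Thus the pole has order exactly $\rho$, and the Tauberian theorem gives \eqref{count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{big}]
Here $T=1$, and the $D_j$ form a basis of $\Pic(X)$ that generates the pseudo-effective cone. So $L=\sum_jl_jD_j$ with all $l_j>0$. We have $a=a(L)=\max_jd_j/l_j$, and $b(L)=|I_0|$, where $I_0=\{j:al_j=d_j\}$. Choose the metrics on the $\mathcal O(D_j)$ so that $\mathsf H_L=H(l,\cdot)$, and define the anticanonical metric by \eqref{compatible}. The height zeta function of $L$ is then $\Zt(sl-d,1)$. By Theorem~\ref{continuation}, it continues past $\Re(s)=a$, with polynomial growth and at most a pole of order $|I_0|$ at $s=a$.

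We must show that this order is attained. In \eqref{formula}, the terms with $I\not\supseteq I_0$ have poles of smaller order. By \eqref{mobius}, the other terms add up to $\int\Av_{I_0}\,d\mu$. For real $s>a$, both $\Phi$ and $\mu$ are nonnegative. So
\[
\int\Av_{I_0}\,d\mu\ge\Av_{I_0}(1)\cdot\mu\bigl(N_{I_0}(\ad_f)K/K\bigr).
\]
At $s=a$, Lemma~\ref{unfold} gives $\Av_\emptyset(1)>0$. Since $\Phi$ is continuous and $N_\emptyset\subseteq N_{I_0}$, also $\Av_{I_0}(1)>0$. By continuity in $s$, we get $\Av_{I_0}(1)\gg1$ for $s$ near $a$. Next, $\mu_p(K_p)\gg1$ for $p\in S$. For $p\notin S$, the proof of Proposition~\ref{local} gives
\[
\mu_p\bigl(N_{I_0}(\QQ_p)K_p/K_p\bigr)\ge1+\sum_{j\in I_0}\ \sum_{\pp\mid p,\ \deg\pp=1}p^{-1-z_j}\,(1+O(p^{-1/2})),
\]
where $z=sl-d$. Hence $\int\Av_{I_0}\,d\mu\gg(s-a)^{-|I_0|}$ as $s\to a^+$. The Tauberian theorem completes the proof.
\end{proof}

\section{Examples}\label{examples}

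\begin{example}
Toric varieties are the case $N=1$, and compactifications of vector groups are the case where $G$ is commutative and unipotent. A flag variety with a rational point has a dense orbit under the unipotent radical $N$ of an opposite parabolic. On a toric bundle over it, as in \cite{StT}, the actions of $N$ and of the torus $T$ of the fibre commute, and $T\times N$ has a dense orbit. In each case Theorem~\ref{main} counts the points of the dense orbit.
\end{example}

\begin{example}
Let $X$ be a smooth projective two-sided compactification of a connected solvable group $T\ltimes N$. As observed in \cite{TT}, the direct product $T\times N$ acts by $x\cdot(t,g)=t^{-1}xg$, with a dense orbit. So Theorem~\ref{main} applies. It is enough that the left action of a maximal torus extend to $X$.
\end{example}

\begin{example}
A Schubert cell in the flag variety of a split group is an orbit of a unipotent group. Take an equivariant resolution of its closure. An ample line bundle on the flag variety pulls back to a big line bundle, and a smooth metric pulls back to a smooth metric. So Theorem~\ref{big} counts the points of the cell with a power saving. For leading terms in this setting, see \cite[Part~III]{TBTT}.
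\end{example}

\begin{example}
Let $N$ be the Heisenberg group, acting on the flag variety $X_0$ of $\mathrm{SL}_3$. The boundary has two components. Removing either one leaves a $\mathbb P^1$-bundle over the quotient of $N$ by a simple root subgroup. It follows that $N_{\{1\}}$ and $N_{\{2\}}$ are the two simple root subgroups. Neither is normal, and together they generate $N$, as Proposition~\ref{generate} requires.

Now take any $c_1,\dots,c_m\in N(k)$. Let $X$ be an equivariant resolution of the closure of $\{(c_1g,\dots,c_mg):g\in N\}$ in $X_0^m$. This is a one-sided compactification of $N$ built from several left translates of a single boundary, much as the special divisors of \cite{Wang} are attached to several translates of one coordinate. Theorems~\ref{main} and~\ref{big} apply for all choices of the $c_i$. The same construction works for any unipotent group and any compactification $X_0$.
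\end{example}

\end{document}
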